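\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\bigskip}

\begin{document}

\noindent{\bf\Large Pointwise summability of Ritt operators in $L^1$}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We determine the positive contractions $T$ of $L^1$ and $L^\infty$ whose Ces\`aro means of order $\alpha\in(0,1)$ satisfy a weak type $(1,1)$ maximal inequality. The answer does not depend on $\alpha$: some power of $T$ must be a Ritt operator in $L^2$. This includes all self-adjoint operators, and for aperiodic convolution powers on $\Z$ it is the bounded angular ratio condition. For self-adjoint Ritt operators we also find all monotone N\"orlund methods, and all gauges of strong summability, that sum $(T^nf)$ almost everywhere for every $f\in L^1$.

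\section{Introduction}\label{s1}

Let $(\Omega,\nu)$ be a $\sigma$-finite measure space. We call $T$ {\it sub-Markov} if it is a positive linear contraction of $L^1$ with $\|Tf\|_\infty\le\|f\|_\infty$ for $f\in L^1\cap L^\infty$. Then $T$ is a contraction of each $L^p$, $1\le p<\infty$, and its $L^2$ adjoint $T^*$ is also sub-Markov. By the Hopf--Dunford--Schwartz theorem (see \cite{Kre}), the averages $(n+1)^{-1}\sum_{k\le n}T^kf$ converge almost everywhere (a.e.) for each $f\in L^1$. We denote the limit by $\overline f$.

How much of this averaging is needed? The Ces\`aro means of order $\alpha\in(0,1)$ and their maximal operator are
\[
C_n^\alpha(T):=\frac1{A_n^\alpha}\sum_{k=0}^nA_{n-k}^{\alpha-1}T^k,
\qquad C_*^\alpha f:=\sup_{n\ge0}|C_n^\alpha(T)f|,
\]
where $A_n^\beta:=\prod_{k=1}^n(1+\beta/k)$. The limiting orders $1$ and $0$ give the ergodic averages and the powers $T^n$. Irmisch \cite{Irm} proved the maximal and pointwise theorems for $C_n^\alpha(T)$ in $L^p$ when $p>1/\alpha$. D\'eniel \cite{Den} showed that convergence can fail at $p=1/\alpha$.

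More is true for a {\it Ritt} operator, that is, a power-bounded operator with
\[
R:=\sup_{n\ge1}n\|T^n-T^{n+1}\|<\infty .
\]
Unless stated otherwise, the Ritt property and the spectrum $\sigma(T)$ refer to $L^2$. If $T$ is a self-adjoint contraction, then $T^2$ is Ritt. For a sub-Markov Ritt operator the powers $T^nf$ themselves converge a.e.\ when $f\in L^p$ and $1<p<\infty$. This is due to Stein \cite{St1} and Rota \cite{Rota} in the self-adjoint case, and to Le Merdy and Xu \cite{LX} in general. For $p=1$ it is false, by an example of Ornstein \cite{Orn}.

Thus in $L^1$ order $1$ always suffices, while order $0$ fails even for self-adjoint operators. To our knowledge the orders in between have not been decided. Our main result settles them for every sub-Markov operator.

\begin{thm}\label{tmain}
For a sub-Markov operator $T$ the following conditions are equivalent.

\noindent{\rm(I)} $T^d$ is a Ritt operator for some integer $d\ge1$.

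\noindent{\rm(II)} $C_*^\alpha$ is of weak type $(1,1)$ for every $\alpha\in(0,1)$.

\noindent{\rm(III)} $C_*^\alpha$ is of weak type $(1,1)$ for some $\alpha\in(0,1)$.

\noindent{\rm(IV)} $C_*^\alpha$ is bounded in $L^p$ for some $\alpha\in(0,1)$ and some $p\in(1,1/\alpha)$.

\medskip
Under these conditions $C_n^\alpha(T)f\to\overline f$ a.e.\ for all $f\in L^1$ and $\alpha\in(0,1)$. If in addition $\sigma(T)\subseteq\D\cup\{1\}$, where $\D$ is the open unit disc, then one can take $d=1$.
\end{thm}

An important class of examples comes from a probability $\mu$ on $\Z$. Given an invertible measure preserving transformation $\tau$, put $T_\mu f:=\sum_k\mu(k)f\circ\tau^k$. We assume that $\mu$ is strictly aperiodic, meaning that $|\widehat\mu(\xi)|<1$ for $0<|\xi|\le\pi$. Following Bellow, Jones and Rosenblatt \cite{BJR}, one says that $\mu$ has {\it bounded angular ratio} if $|1-\widehat\mu|\le c(1-|\widehat\mu|)$. For $1<p<\infty$ this condition characterizes a.e.\ convergence of $T_\mu^nf$ for all $\tau$ and all $f\in L^p$ (see \cite{BJR,Los,CCL}). The known positive results for $p=1$ assume more, such as a second moment, monotonicity of $\mu$, or smoothness of $\widehat\mu$; see \cite{BJR,BC,Cuny}. For any positive order no such assumption is needed.

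\begin{thm}\label{tconv}
Let $\mu$ be a strictly aperiodic probability on $\Z$ and let $\alpha\in(0,1)$. The following conditions are equivalent.

\noindent{\rm(I)} $\mu$ has bounded angular ratio.

\noindent{\rm(II)} For convolution by $\mu$ on $\Z$, the operator $C_*^\alpha$ is of weak type $(1,1)$.

\noindent{\rm(III)} $C_n^\alpha(T_\mu)f$ converges a.e.\ for every invertible measure preserving transformation of a probability space and every $f\in L^1$.
\end{thm}

The original $L^1$ question for convolution powers (see \cite[Question 1]{Cuny}) is the case $\alpha=0$. We do not decide that case, even for symmetric $\mu$.

For general self-adjoint operators, however, we can say exactly how far the averaging may be reduced. Let $w_0\ge w_1\ge\cdots\ge0$ with $w_0>0$, put $W_n:=\sum_{k\le n}w_k$, and define the N\"orlund means
\[
N_n(T):=W_n^{-1}\sum_{k=0}^nw_{n-k}T^k .
\]

\begin{thm}\label{tnor}
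The following conditions on $(w_k)$ are equivalent.

\noindent{\rm(I)} There is a constant $c$ such that
\begin{equation}\label{eht}
\sum_{k=0}^n\frac{W_k}{k+1}\le c\,W_n\qquad\mbox{for all }n\ge0.
\end{equation}

\noindent{\rm(II)} For every sub-Markov Ritt operator $T$, the operator $f\mapsto\sup_n|N_n(T)f|$ is of weak type $(1,1)$, and $N_n(T)f\to\overline f$ a.e.\ for all $f\in L^1$.

\noindent{\rm(III)} For every self-adjoint sub-Markov Ritt operator $T$ on a probability space and every $f\in L^1$, one has $\sup_n|N_n(T)f|<\infty$ a.e.
\end{thm}

\begin{thm}\label{tstrong}
Let $\Phi\colon[0,\infty)\to[0,\infty)$ be continuous and non-decreasing with $\Phi(0)=0$. The following conditions are equivalent.

\noindent{\rm(I)} There is an $a>0$ such that $\Phi(t)\le e^{at}$ for all large $t$.

\noindent{\rm(II)} For every self-adjoint sub-Markov Ritt operator $T$ and every $f\in L^1$,
\[
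\lim_{N\to\infty}\frac1N\sum_{n=1}^N\Phi(|T^nf-\overline f|)=0\quad\mbox{a.e.}
\]
\end{thm}

Both thresholds are familiar from Fourier series. Condition (\ref{eht}) is that of Hille and Tamarkin \cite{HT}, and Theorem~\ref{tstrong} is parallel to the results of Rodin \cite{Rod} and Karagulyan \cite{Kar}.

Our estimates also apply along sparse sequences.

\begin{cor}\label{csparse}
Let $T$ be a sub-Markov Ritt operator, and let $n_1<n_2<\cdots$ be positive integers with $\inf_kn_{2k}/n_k>1$. Then
$N^{-1}\sum_{k\le N}|T^{n_k}f-\overline f|^q\to0$ a.e.\ for all $f\in L^1$ and $q\in[1,\infty)$.
\end{cor}

In particular, Ritt operators satisfy the $L^1$ ergodic theorem along the squares and along the primes. For measure preserving transformations both statements are false \cite{BM,LaV}.

The positive results rest on a decomposition of $T^nf$ given in Section~\ref{s3}. We use the filling scheme of Chacon and Ornstein \cite{CO} to absorb the mass of $f$ at height $\lambda$, and we discard the saturated set. Spector and Stockdale \cite{SS} use partial balayage in the same role for the Euclidean heat semigroup. The filling scheme also records the time at which each piece of mass is absorbed, and this allows us to sum over dyadic ranges of $n$. Section~\ref{s4} derives the summability results, Section~\ref{s5} proves that the Ritt condition is necessary, and Section~\ref{s6} gives the counterexamples.

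We shall rely on the following known maximal theorem.

\begin{thm}\label{tmax}
Let $T$ be a sub-Markov Ritt operator. For each $p\in(1,\infty)$ there is a constant $K_p$ such that
\[
\Big\|\sup_{n\ge0}|T^nf|\Big\|_p\le K_p\|f\|_p,\qquad
\Big\|\sup_{n\ge0}|T^{*n}f|\Big\|_p\le K_p\|f\|_p
\]
for all $f\in L^p$. If $T$ is self-adjoint one can take $K_p=2p/(p-1)$.
\end{thm}

Indeed, $T$ and $T^*$ are Ritt in $L^p$ by Blunck's interpolation theorem \cite{Blu}, and the inequality for positive Ritt contractions of $L^p$ is in \cite{LX}. For self-adjoint $T$ the even powers satisfy it with constant $p/(p-1)$ by \cite{Rota,Starr}, and the odd powers are treated by replacing $f$ with $Tf$.

\section{Preliminaries}\label{s2}

This section collects notation and three elementary lemmas. We write $q'=q/(q-1)$ and $t_+=\max(t,0)$. The map $f\mapsto\overline f$ is linear, and $\|\overline f\|_1\le\|f\|_1$ by Fatou's lemma. For $\alpha\in(0,1)$ the numbers $A_k^{\alpha-1}$ decrease with $k$, and
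\begin{equation}\label{eA}
\sum_{k=0}^nA_k^{\alpha-1}=A_n^\alpha,\qquad
A_n^{\alpha-1}=\frac{\alpha A_n^\alpha}{n+\alpha},\qquad
(n+1)^\alpha\le A_n^\alpha\le e(n+1)^\alpha .
\end{equation}
A Ritt operator satisfies
\begin{equation}\label{ediff}
\|T^a-T^{a+b}\|\le Rb/a
\end{equation}
for integers $a\ge1$, $b\ge0$. We also recall from \cite{Lyu,NZ} that a contraction $T$ is Ritt if and only if
\begin{equation}\label{eres}
\sup_{|z|>1}|z-1|\,\|(zI-T)^{-1}\|<\infty .
\end{equation}

In the next two lemmas $T$ is a sub-Markov Ritt operator.

\begin{lemma}\label{ldual}
Let $q\in(1,\infty)$. For any non-negative $g_k\in L^q$ and any integers $r_k\ge0$,
\[
\Big\|\sum_kT^{r_k}g_k\Big\|_q\le K_{q'}\Big\|\sum_kg_k\Big\|_q .
\]
\end{lemma}
\pf For $0\le h\in L^{q'}$ one has $\int h\sum_kT^{r_k}g_k\le\int(\sup_nT^{*n}h)\sum_kg_k$. Apply H\"older's inequality and Theorem~\ref{tmax}. \eop

\begin{lemma}\label{ldense}
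If $g\in L^1\cap L^2$ then $T^ng\to\overline g$ a.e.
\end{lemma}
\pf By Theorem~\ref{tmax}, the $g\in L^2$ for which $T^ng$ converges a.e.\ form a closed subspace. It contains the fixed vectors. It contains the range of $I-T$, because $\sum_n\|T^n(I-T)h\|_2^2<\infty$. By the mean ergodic theorem it is all of $L^2$. The limit agrees with that of the averages. \eop

The third lemma reduces N\"orlund means to means of $q$-th powers.

\begin{lemma}\label{lholder}
If $(w_k)$ satisfies {\rm(\ref{eht})}, then there are $q\in(1,\infty)$ and $c'>0$ such that
\[
W_n^{-1}\sum_{k=0}^nw_{n-k}|x_k|\le c'\Big(\frac1{n+1}\sum_{k=0}^n|x_k|^q\Big)^{1/q}
\]
for all $n$ and all scalars $x_k$. For $w_k=A_k^{\alpha-1}$ this holds with $q=2/\alpha$ and an absolute constant $c'$.
\end{lemma}
\pf Let $H_n$ be the left side of (\ref{eht}). We may assume $c\ge2$, and we put $\beta=1/c$. Since $w_k\le W_k/(k+1)$, we have $W_n\le H_n\le cW_n$. Hence
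\[
H_{n-1}=H_n-\frac{W_n}{n+1}\le\Big(1-\frac\beta{n+1}\Big)H_n .
\]
Iteration gives $H_k\le((k+2)/(n+2))^\beta H_n$ for $k\le n$, and so
\[
w_k/W_n\le2c\,(k+1)^{\beta-1}(n+1)^{-\beta}.
\]
Take $q=2/\beta$. Then $(1-\beta)q'<1$, so the $\ell^{q'}$ norm of $(w_k/W_n)_{k\le n}$ is $O((n+1)^{-1/q})$. H\"older's inequality gives the first claim.

For the Ces\`aro weights take $q=2/\alpha$ and put $\gamma=1-(1-\alpha)q'=\alpha q'/2$. By (\ref{eA}) the same norm is at most an absolute constant times
\[
(n+1)^{-\alpha}\Big(1+\alpha\sum_{k=1}^nk^{\gamma-1}\Big)^{1/q'}
\le(n+1)^{-\alpha}(1+2n^\gamma)^{1/q'}\le3(n+1)^{-1/q}.
\]
This gives the second claim. \eop

\section{A basic estimate}\label{s3}

Divide the non-negative integers into the blocks
\[
I_j:=\{n\colon 2^j\le n+1<2^{j+1}\},\qquad j\ge0 .
\]
The next theorem shows that, outside one set of the expected size, the excess of $|T^nf|$ over $\lambda$ has moments of all orders, and these moments are summable over the blocks.

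\begin{thm}\label{tbasic}
Let $T$ be a sub-Markov Ritt operator, and put $c_0:=1+K_2^4(1+2R)^2$. For every $f\in L^1$ and $\lambda>0$ there is a set $E$ with $\nu(E)\le c_0\lambda^{-1}\|f\|_1$ such that
\[
\sum_{j\ge0}\,\max_{n\in I_j}\int_{\Omega\setminus E}\big(\lambda^{-1}|T^nf|-1\big)_+^q\,d\nu
\le2K_{q'}^q\,\lambda^{-1}\|f\|_1
\]
for all $q\in(1,\infty)$.
\end{thm}

For the proof we need the filling scheme of \cite{CO} in the following form.

\begin{lemma}\label{lfill}
Let $0\le f\in L^1$ and $\lambda>0$. There are functions $u_k\ge0$ and a set $D$ such that $u:=\sum_{k\ge0}u_k$ satisfies $u\le\lambda$ and $\|u\|_1\le\|f\|_1$, such that $\nu(D)\le\lambda^{-1}\|f\|_1$, and such that
\[
T^nf=\sum_{k=0}^nT^{n-k}u_k\quad\mbox{a.e.\ on }\Omega\setminus D
\]
for all $n\ge0$.
\end{lemma}
\pf Put $h_0=f$ and define recursively
\[
u_n:=\min\Big(h_n,\ \lambda-\sum_{k<n}u_k\Big),\qquad r_n:=h_n-u_n,\qquad h_{n+1}:=Tr_n .
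\]
These functions are non-negative, and $u\le\lambda$. Since $\|h_{n+1}\|_1\le\|h_n\|_1-\|u_n\|_1$, we get $\|u\|_1\le\|f\|_1$. By induction,
\[
T^nf=r_n+\sum_{k=0}^nT^{n-k}u_k .
\]
Wherever $r_n>0$ one has $\sum_{k\le n}u_k=\lambda$. Thus $D:=\{u=\lambda\}$ has the required properties. \eop

\noindent{\bf Proof of Theorem~\ref{tbasic}.}
Because $|T^nf|\le T^n|f|$, we may assume $f\ge0$. Take $u_k$, $u$ and $D$ from Lemma~\ref{lfill}, and put $U_j:=\sum_{k\in I_j}u_k$, with $I_{-1}=\emptyset$. For $n\in I_j$ we separate the mass absorbed long before time $n$ from the mass absorbed recently:
\[
a_n:=\sum_{i\le j-2}\ \sum_{k\in I_i}T^{n-k}u_k,\qquad
b_n:=\sum_{k\in I_{j-1}\cup I_j,\ k\le n}T^{n-k}u_k .
\]
Then $T^nf=a_n+b_n$ outside $D$. Lemma~\ref{ldual} and the bound $U_{j-1}+U_j\le\lambda$ give
\[
\|b_n\|_q^q\le K_{q'}^q\|U_{j-1}+U_j\|_q^q\le K_{q'}^q\lambda^{q-1}\|U_{j-1}+U_j\|_1
\]
for $n\in I_j$. Therefore
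\begin{equation}\label{eb}
\sum_j\max_{n\in I_j}\|\lambda^{-1}b_n\|_q^q\le2K_{q'}^q\lambda^{-1}\|f\|_1 .
\end{equation}

We next estimate $\sup_na_n$ in $L^2$. Let $l_j=2^j-1$ and $m_j=2^{j+1}-2$ be the endpoints of $I_j$, and put
\[
y_i:=\sum_{k\in I_i}T^{m_i-k}u_k,\qquad y:=\sum_{i\ge0}y_i .
\]
The $y_i$ are non-negative, so Lemma~\ref{ldual} yields
\begin{equation}\label{ey}
\sum_i\|y_i\|_2^2\le\|y\|_2^2\le K_2^2\|u\|_2^2\le K_2^2\lambda\|f\|_1 .
\end{equation}
For $j\ge2$ define
\[
d_j:=\sum_{i\le j-2}(T^{l_j-m_i}-T^{l_j})y_i .
\]
In this sum $l_j-m_i\ge2^{j-1}$ and $m_i\le2^{i+1}$. Hence (\ref{ediff}) gives $\|d_j\|_2\le R\sum_{i\le j-2}2^{i+2-j}\|y_i\|_2$, and by Young's inequality for sequences,
\begin{equation}\label{ed}
\sum_j\|d_j\|_2^2\le4R^2\sum_i\|y_i\|_2^2 .
\end{equation}

For $n\in I_0\cup I_1$ we have $a_n=0$, while for $n\in I_j$ with $j\ge2$,
\[
a_n=\sum_{i\le j-2}T^{n-m_i}y_i=T^n\sum_{i\le j-2}y_i+T^{n-l_j}d_j .
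\]
Writing ${\cal M}g:=\sup_{n\ge0}|T^ng|$, we obtain
\[
\sup_na_n\le{\cal M}y+\Big(\sum_j({\cal M}d_j)^2\Big)^{1/2}.
\]
By Theorem~\ref{tmax}, (\ref{ey}) and (\ref{ed}),
\[
\Big\|\sup_na_n\Big\|_2\le K_2^2(1+2R)(\lambda\|f\|_1)^{1/2}.
\]
Thus $E:=D\cup\{\sup_na_n>\lambda\}$ has measure at most $c_0\lambda^{-1}\|f\|_1$. Outside $E$ one has $T^nf\le\lambda+b_n$ for all $n$, and (\ref{eb}) finishes the proof. \eop

\section{Summability results}\label{s4}

We now prove the positive statements of the introduction. Call a sequence of integers $0\le n_1<n_2<\cdots$ {\it admissible} if
\[
\kappa:=\sup_j\sum_{k\colon n_k\in I_j}k^{-1}<\infty .
\]
For $n_k=k-1$ one has $\kappa=1$. For an admissible sequence, Theorem~\ref{tbasic} implies that
\begin{equation}\label{eseq}
\int_{\Omega\setminus E}\ \sum_{k\ge1}\frac1k\big(\lambda^{-1}|T^{n_k}f|-1\big)_+^q\,d\nu
\le2\kappa K_{q'}^q\lambda^{-1}\|f\|_1 .
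\end{equation}

\begin{prop}\label{pq}
Let $T$ be a sub-Markov Ritt operator, let $(n_k)$ be admissible, and let $q\in(1,\infty)$. Then
\[
G_qf:=\sup_{N\ge1}\Big(\frac1N\sum_{k=1}^N|T^{n_k}f|^q\Big)^{1/q}
\]
is of weak type $(1,1)$ with constant at most $(c_0+2\kappa)(1+K_{q'})$. Moreover,
$N^{-1}\sum_{k\le N}|T^{n_k}f-\overline f|^q\to0$ a.e.\ for every $f\in L^1$.
\end{prop}
\pf Let $V$ be the integrand in (\ref{eseq}). By Minkowski's inequality, $G_qf\le\lambda(1+V^{1/q})$. Hence
\[
\nu\{G_qf>(1+K_{q'})\lambda\}\le\nu(E)+\nu(\{V>K_{q'}^q\}\setminus E)
\le(c_0+2\kappa)\lambda^{-1}\|f\|_1 .
\]
For the second statement write $f=g+h$ with $g\in L^1\cap L^2$. Lemma~\ref{ldense} gives
\[
\limsup_{N\to\infty}\Big(\frac1N\sum_{k\le N}|T^{n_k}f-\overline f|^q\Big)^{1/q}\le G_qh+|\overline h|\quad\mbox{a.e.}
\]
The right side tends to $0$ in measure as $\|h\|_1\to0$. \eop

\noindent{\bf Proof of Corollary~\ref{csparse}.}
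Choose an integer $l\ge1$ such that $n_{2^lk}>2n_k$ for all $k$. Note that $\max I_j=2\min I_j$. So if $k_0$ is the least index with $n_{k_0}\in I_j$, then every such index lies in $[k_0,2^lk_0)$. It follows that $\kappa\le l$, and Proposition~\ref{pq} applies. The case $q=1$ follows from the case $q=2$. \eop

\noindent{\bf Proof of (I)$\Rightarrow$(II) in Theorem~\ref{tnor}.}
Apply Lemma~\ref{lholder} to $x_k=T^kf$ and to $x_k=T^kf-\overline f$. Then use Proposition~\ref{pq} with $n_k=k-1$. \eop

\noindent{\bf Proof of (I)$\Rightarrow$(II) and of convergence in Theorem~\ref{tmain}.}
Let $T^d$ be Ritt and put $q=2/\alpha$. Splitting into residue classes modulo $d$ gives
\[
\frac1N\sum_{n<N}|T^nf|^q\le\sum_{i=0}^{d-1}\frac1N\sum_{k<N}|(T^d)^kT^if|^q .
\]
So (II) follows from Lemma~\ref{lholder} and Proposition~\ref{pq} applied to $T^d$.

Let $f_i$, $0\le i<d$, be the limit of the $T^d$-averages of $T^if$, and extend $(f_i)$ with period $d$. The same splitting shows that $N^{-1}\sum_{n<N}|T^nf-f_n|^q\to0$ a.e. By Lemma~\ref{lholder}, the means of order $\alpha$ of $(T^nf-f_n)$ tend to $0$ a.e. Since $A_k^{\alpha-1}$ decreases from $1$, each residue class has total weight $d^{-1}+O(1/A_n^\alpha)$ in $C_n^\alpha$. Thus $C_n^\alpha(T)f\to d^{-1}\sum_{i<d}f_i=\overline f$ a.e. \eop

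\noindent{\bf Proof of (I)$\Rightarrow$(II) in Theorem~\ref{tstrong}.}
We first show that for every $b>0$,
\begin{equation}\label{eexp}
\sup_N\frac1N\sum_{n=1}^Ne^{b|T^nf|}<\infty\quad\mbox{a.e.}
\end{equation}
Put $\lambda=(4eb)^{-1}$ and write $f=g+h$ with $g\in L^1\cap L^\infty$. Let $E$ be the set given by Theorem~\ref{tbasic} for $h$ and $\lambda$; it does not depend on $q$. Since $T$ is self-adjoint, $K_{q'}=2q$. Take (\ref{eseq}) for $h$ with $n_k=k$, multiply by $(b\lambda)^q/q!$, and sum over the integers $q\ge2$. With $\varphi(t):=e^t-1-t$, this gives
\[
\int_{\Omega\setminus E}\sum_{n\ge1}\frac1n\,\varphi\big(b(|T^nh|-\lambda)_+\big)\,d\nu
\le2\kappa\lambda^{-1}\|h\|_1\sum_{q\ge2}(2eb\lambda)^q<\infty .
\]
Now $e^t\le2\varphi(t)+4$ and $|T^ng|\le\|g\|_\infty$, so (\ref{eexp}) holds a.e.\ outside $E$. As $\nu(E)\le c_0\lambda^{-1}\|h\|_1$ can be made arbitrarily small, (\ref{eexp}) follows.

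Given $\varepsilon>0$, condition (I) provides a $c$ with $\Phi(t)\le\varepsilon+c\,te^{at}$ for all $t\ge0$. Apply the Cauchy--Schwarz inequality, (\ref{eexp}) with $b=2a$, and Proposition~\ref{pq} with $q=2$. The upper limit of the means in (II) is then at most $\varepsilon$ a.e. \eop

We close this section with the continuous time version. It concerns the fractional averages used in Stein's proof of his maximal theorem \cite[Chapter III]{St3}.

\begin{cor}
Let $(T_t)_{t\ge0}$ be a $C_0$ semigroup in $L^1$ of self-adjoint sub-Markov operators, and let $\alpha\in(0,1)$. Then
\[
f\mapsto\sup_{t>0}t^{-\alpha}\int_0^t(t-s)^{\alpha-1}|T_sf|\,ds
\]
is of weak type $(1,1)$, with a constant depending only on $\alpha$.
\end{cor}
\pf Let $f\ge0$, and use a jointly measurable version of $T_sf(x)$. By H\"older's inequality it is enough to treat
$\sup_t(t^{-1}\int_0^t(T_sf)^q\,ds)^{1/q}$ with $q=2/\alpha$.

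For $\varepsilon=2^{-l}$ put $f_\varepsilon:=\varepsilon^{-1}\int_0^\varepsilon T_sf\,ds$. Then $T_\varepsilon^nf_\varepsilon$ is the mean of $T_sf$ over $[n\varepsilon,(n+1)\varepsilon]$. By Lebesgue's differentiation theorem and Fatou's lemma, our supremum is at most $\liminf_{l\to\infty}G_qf_\varepsilon$ a.e., where $G_q$ is formed with $T_\varepsilon$ and $n_k=k-1$. Since $\sigma(T_\varepsilon)\subseteq[0,1]$, we have $R\le1$. Thus the constant in Proposition~\ref{pq} depends only on $q$. Fatou's lemma for the level sets completes the proof. \eop

\section{Necessity of the Ritt condition}\label{s5}

The idea of this section is that an approximate eigenvector, with eigenvalue $e^{i\phi}$ close to $1$, makes $T$ imitate a slow rotation of the circle. For such rotations $C_*^\alpha$ is not uniformly bounded in $L^p$ when $p<1/\alpha$. The first lemma makes the imitation precise.

\begin{lemma}\label{lrot}
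Let $p\in(1,\infty)$ and let $h$ be a Lipschitz function on the unit circle. Put $F(z):=|z|^{2/p}h(z/|z|)$, with $F(0):=0$. There is a constant $c$, depending only on $p$ and $h$, such that
\[
\|S(F(g))-F(\zeta g)\|_p\le c\,\|Sg-\zeta g\|_2^{\min(1/2,1/p)}
\]
whenever $S$ is sub-Markov, $|\zeta|=1$, and $g$ is a simple function with $\|g\|_2=1$.
\end{lemma}
\pf Write $g=\sum_{i\ge1}z_i1_{B_i}$ with finitely many disjoint sets $B_i$ of finite measure. Put $\pi_i:=S1_{B_i}$, $\pi_0:=1-\sum_{i\ge1}\pi_i\ge0$, $z_0:=0$ and $v:=\zeta g$. Then
\begin{equation}\label{eF}
|S(F(g))-F(v)|\le\sum_{i\ge0}\pi_i|F(z_i)-F(v)| .
\end{equation}
The function
\[
V:=\sum_{i\ge0}\pi_i|z_i-v|^2=S(|g|^2)-2\,{\rm Re}(\bar v\,Sg)+|v|^2
\]
satisfies $\|V\|_1\le2-2\,{\rm Re}\langle Sg,v\rangle\le2\|Sg-v\|_2$.

If $p\ge2$, then $|F(z)-F(z')|\le c|z-z'|^{2/p}$. By Jensen's inequality (\ref{eF}) is at most $cV^{1/p}$, and the claim follows.

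If $p<2$, put $\beta=2/p-1\in(0,1)$. Then $|F(z)-F(z')|\le c|z-z'|(|z|+|z'|)^\beta$. By the Cauchy--Schwarz and Jensen inequalities, (\ref{eF}) is at most $cV^{1/2}U^{\beta/2}$, where $U:=2S(|g|^2)+2|g|^2$. Since $\|U\|_1\le4$ and $1/p=(1+\beta)/2$, H\"older's inequality gives the claim. \eop

\begin{prop}\label{plow}
If $T$ satisfies condition {\rm(IV)} of Theorem~\ref{tmain}, then there is an $\eta>0$ such that
\[
\|Tg-e^{i\phi}g\|_2\ge\eta|\phi|\,\|g\|_2
\]
for all $g\in L^2$ and $\phi\in[-\eta,\eta]$.
\end{prop}
\pf Let $\alpha$ and $p$ be as in (IV), and let $K$ be the norm of $C_*^\alpha$ in $L^p$. Suppose the conclusion fails. Then for arbitrarily small $\varepsilon>0$ there are $\phi$ with $0<|\phi|\le\varepsilon$ and a simple function $g$ with $\|g\|_2=1$ such that $\|Tg-e^{i\phi}g\|_2\le\varepsilon|\phi|$. By complex conjugation we may take $\phi>0$. Telescoping gives
\begin{equation}\label{eapp}
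\|T^kg-e^{ik\phi}g\|_2\le4\pi\varepsilon\qquad\mbox{for }0\le k\le4\pi/\phi .
\end{equation}

Fix an integer $M\ge8$, put $\delta=2\pi/M$, and assume $\varepsilon\le\delta/2$. Choose a Lipschitz function $0\le h\le1$ with $h(e^{is})=1$ for $|s|\le2\delta$ and $h(e^{is})=0$ for $3\delta\le|s|\le\pi$. Let $F$ be as in Lemma~\ref{lrot}. The mean of $\|F(e^{is}g)\|_p^p$ over $s\in[-\pi,\pi]$ is less than $\delta$. After multiplying $g$ by a unimodular constant we may therefore assume that $\|F(g)\|_p\le\delta^{1/p}$.

Put $r=\lfloor\delta/\phi\rfloor$. For $M\le l<2M$ put $n(l)=\lfloor l\delta/\phi\rfloor$, so that $r\le n(l)\le4\pi/\phi-1$, and define
\[
X_l:=\frac1{A_{n(l)}^\alpha}\sum_{k=0}^{n(l)}A^{\alpha-1}_{n(l)-k}F(e^{ik\phi}g).
\]
If $g(x)\ne0$, then for one of these $l$ the argument of $e^{il\delta}g(x)$ lies in $[-\delta/2,\delta/2]$. For this $l$ and $n(l)-r\le k\le n(l)$, the argument of $e^{ik\phi}g(x)$ lies in $[-2\delta,2\delta]$, so $F(e^{ik\phi}g(x))=|g(x)|^{2/p}$. These terms have total weight $A_r^\alpha/A^\alpha_{n(l)}$. By (\ref{eA}),
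\[
\max_lX_l\ge e^{-1}(\delta/4\pi)^\alpha|g|^{2/p}.
\]
On the other hand, Lemma~\ref{lrot} and (\ref{eapp}) give
\[
\|X_l-C^\alpha_{n(l)}(T)(F(g))\|_p\le c\,\varepsilon^{\min(1/2,1/p)},
\]
where $c$ depends only on $p$ and $h$. Consequently
\[
e^{-1}(\delta/4\pi)^\alpha\le K\delta^{1/p}+cM\varepsilon^{\min(1/2,1/p)} .
\]
Let $\varepsilon\to0$ and then $M\to\infty$. Since $\alpha<1/p$, this is a contradiction. \eop

\noindent{\bf End of the proof of Theorem~\ref{tmain}.}
(II)$\Rightarrow$(III) is trivial. (III)$\Rightarrow$(IV) follows by Marcinkiewicz interpolation with the $L^\infty$ bound.

(IV)$\Rightarrow$(I): let $\zeta\in\sigma(T)$ with $|\zeta|=1$. As a boundary point of the spectrum, $\zeta$ is an approximate eigenvalue. Lemma~\ref{lrot} with $p=2$ and $h(z)=z^l$ shows that every power $\zeta^l$ is one too. By Proposition~\ref{plow}, no power of $\zeta$ equals $e^{i\phi}$ with $0<|\phi|\le\eta$. Hence $\zeta$ is a root of unity of order at most $2\pi/\eta$, and so $\sigma(T^d)\subseteq\D\cup\{1\}$ for some $d$.

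Fix any $d$ with this property. By (\ref{eA}), $C_n^\alpha(T^d)f\le c\,C_{dn}^\alpha(T)f$ for $f\ge0$, with $c$ independent of $n$. Thus $S:=T^d$ also satisfies (IV). Let $\eta$ now be given by Proposition~\ref{plow} for $S$. If $z=\rho e^{i\phi}$ with $\rho>1$ and $|\phi|\le\eta$, and if $\|g\|_2=1$, then
\[
\|(zI-S)g\|_2\ge\max\{\rho-1,\ \eta|\phi|-(\rho-1)\}\ge c'|z-1|
\]
with $c'>0$ depending only on $\eta$. The remaining $z$ with $|z|>1$ stay at a positive distance from $\sigma(S)$, and the resolvent is $O(|z|^{-1})$ at infinity. Therefore $S$ satisfies (\ref{eres}) and is a Ritt operator. This also proves the last assertion of the theorem. \eop

\noindent{\bf Proof of Theorem~\ref{tconv}.}
In every system $T_\mu$ is normal, with spectrum contained in the range of $\widehat\mu$, and hence in $\D\cup\{1\}$. Under (I) the spectral theorem shows that $T_\mu$ is Ritt. So (II) and (III) follow from Theorem~\ref{tmain}.

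For the converses, consider the shift on $\Z$ in case (II), and an irrational rotation of the circle in case (III). In the latter case the operators $C_n^\alpha(T_\mu)$ commute with translations, so their a.e.\ convergence on $L^1$ implies that $C_*^\alpha$ is of weak type $(1,1)$, by Stein's theorem \cite{St2}. In both cases $\sigma(T_\mu)$ is the whole range of $\widehat\mu$, and Theorem~\ref{tmain} shows that $T_\mu$ is Ritt. Thus $n|z|^n|1-z|\le R$ for all $n$ and all $z$ in this range. When $1/2\le|z|<1$, the choice $n=\lceil(1-|z|)^{-1}\rceil$ gives $|1-z|\le8R(1-|z|)$. This proves (I). \eop

\section{Counterexamples}\label{s6}

It remains to prove the necessity of the conditions in Theorems~\ref{tnor} and~\ref{tstrong}. We use the following quantitative form of Ornstein's example, which is proved in the Appendix. Its mechanism, the delayed release of mass stored on a set of very small measure, comes from Ornstein \cite{Orn} and Tao \cite{Tao}. What matters here is that peaks of height $L/40$ last for a time $4^{-L}$.

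\begin{prop}\label{pex}
For every integer $L\ge1$ there are a finite probability space, a self-adjoint generator $Q$ of an irreducible Markov chain on it, a function $f\ge0$ with $\|f\|_1=1$, and a set $B$ of measure at least $1/3$, with the following property. For each $x\in B$ there is a closed interval $J_x\subseteq[1,2]$ of length $4^{-L}$ such that
\[
e^{tQ}f(x)\ge L/40\qquad\mbox{for all }t\in J_x .
\]
\end{prop}

We combine a sequence of these chains into one operator.

\begin{lemma}\label{lprod}
Let $L_i$ and $D_i$, $i\ge1$, be positive integers. There are a self-adjoint Markov operator $T$ on a probability space, with $\sigma(T)\subseteq[0,1]$, and a function $0\le f\in L^1$ with $\overline f=1$, such that the following holds for almost every $x$. For infinitely many $i$ there is a closed interval $J\subseteq[D_i,2D_i]$ of length $4^{-L_i}D_i$ with
\[
T^nf(x)\ge2^{-i}L_i/40\qquad\mbox{for all integers }n\in J .
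\]
\end{lemma}
\pf Take $Q_i$, $f_i$ and $B_i$ from Proposition~\ref{pex} with $L=L_i$. On the product of the probability spaces, let $T$ move the coordinates independently, the $i$-th by the matrix $e^{Q_i/D_i}$. On functions of finitely many coordinates $T$ is a tensor product of non-negative self-adjoint operators. Hence it is self-adjoint with spectrum in $[0,1]$.

Put $f(x):=\sum_i2^{-i}f_i(x_i)$. Irreducibility gives $\overline{f_i}=1$, so $\overline f=1$. Also $T^nf(x)\ge2^{-i}e^{nQ_i/D_i}f_i(x_i)$. By the Borel--Cantelli lemma, almost surely $x_i\in B_i$ for infinitely many $i$. For these $i$ take $J=D_iJ_{x_i}$. \eop

\noindent{\bf End of the proof of Theorem~\ref{tnor}.}
(II)$\Rightarrow$(III) is clear. We assume that (I) fails and disprove (III).

We claim that for each $\delta\in(0,1)$ there are arbitrarily large $n$ with
\begin{equation}\label{econc}
W_{\lfloor\delta n\rfloor}\ge W_n/2 .
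\end{equation}
Indeed, let $H_n$ be the left side of (\ref{eht}) and put $m=\lfloor\delta n\rfloor$. Then $H_n\le H_m+W_n/\delta$. If (\ref{econc}) failed for all large $n$, we would have $H_n/W_n\le\frac12H_m/W_m+1/\delta$ for those $n$, and (\ref{eht}) would follow by induction.

Put $L_i=4^i$ and $\delta_i=4^{-L_i}/8$. Choose $n=n_i$ satisfying (\ref{econc}) with $\delta=\delta_i$, so large that $D_i:=\lfloor n_i/2\rfloor$ satisfies $4^{-L_i}D_i\ge\delta_in_i+1$. Apply Lemma~\ref{lprod}. Given $x$, $i$ and $J$ as there, let $n$ be the largest integer in $J$. Then $n\le n_i$, and $n-k\in J$ for $0\le k\le\delta_in_i$. Hence
\[
N_n(T)f(x)\ge\frac{W_{\lfloor\delta_in_i\rfloor}}{W_{n_i}}\cdot\frac{2^i}{40}\ge\frac{2^i}{80}.
\]
So $\sup_nN_n(T)f=\infty$ a.e. \eop

\noindent{\bf End of the proof of Theorem~\ref{tstrong}.}
Suppose that (I) fails. For each $i$ we can then choose $t_i>0$ such that
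\[
\Phi(t_i)\ge i\,4^{L_i},\qquad\mbox{where }L_i:=\lceil40\cdot2^i(t_i+1)\rceil .
\]
Apply Lemma~\ref{lprod} with $D_i=4^{L_i}$. Each interval $J$ has length $1$, so it contains an integer $n\le2D_i$, and $T^nf(x)-\overline f(x)\ge t_i$ for this $n$. The mean in (II) with $N=2D_i$ is therefore at least $i/2$. Thus these means are unbounded a.e. \eop

The same example determines how the weak type constant grows as the order tends to $0$.

\begin{cor}
Let $\Lambda(\alpha)$ be the supremum of the weak type $(1,1)$ constants of $C_*^\alpha$ over all self-adjoint sub-Markov operators. There is an absolute constant $c$ such that $c^{-1}\le\alpha\Lambda(\alpha)\le c$ for all $\alpha\in(0,1)$.
\end{cor}
\pf For the upper bound, follow the proof of (I)$\Rightarrow$(II) in Theorem~\ref{tmain} with $d=2$. For $T^2$ one has $R\le1$, $K_2=4$ and $K_{q'}=4/\alpha$, and the constant in Lemma~\ref{lholder} is absolute.

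For the lower bound, take $L=\lceil1/\alpha\rceil$ in Proposition~\ref{pex} and put $T=\exp(4^{-L}Q)$. For each $x\in B$ there is an $n\le2\cdot4^L$ with $T^nf(x)\ge L/40$. Since $\alpha L\le2$, (\ref{eA}) gives $A_n^\alpha\le48e$. Hence $C_*^\alpha f\ge L/(1920e)$ on $B$. \eop

\section{Appendix}

Here we prove Proposition~\ref{pex}. For $y\in Y:=\{0,1\}^L$ put
\[
t(y):=1+\sum_{j=1}^Ly_j4^{-j}\in[1,4/3].
\]
Let $M\ge1$ and $\varepsilon\in[0,1/3]$ be parameters to be chosen. We define a continuous time chain $(X_t)$ on $Y\times\{0,\ldots,M\}$ with two kinds of transitions.

First, for $1\le i\le M$ the chain moves from $(y,i)$ to $(y,i-1)$ at rate $M/t(y)$, and from $(y,i-1)$ to $(y,i)$ at rate $\varepsilon M/t(y)$. Second, at level $0$ there are $L$ independent Poisson clocks. The $j$-th has rate $4^j$, and when it rings the coordinates $y_j,\ldots,y_L$ are replaced by independent fair bits. The chain starts at $(y',M)$, with $y'$ uniformly distributed in $Y$.

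We first take $\varepsilon=0$. Given $y'$, the time $\theta$ of arrival at level $0$ has mean $t(y')$ and variance $t(y')^2/M$. Fix $M$ so large that, for every $y'$,
\begin{equation}\label{etheta}
|\theta-t(y')|\le4^{-L}/6
\end{equation}
with probability at least $7/8$.

Fix $y\in Y$ and $t\in J_y:=[t(y),t(y)+4^{-L}]\subseteq[1,2]$. For each $j$ with $y_j=1$, let $Y_j$ be the set of $y'$ that agree with $y$ before place $j$ and have $y'_j=0$. These sets are disjoint, and $Y_j$ has probability $2^{-j}$. For $y'\in Y_j$ one has $\frac234^{-j}\le t(y)-t(y')\le\frac434^{-j}$. So (\ref{etheta}) implies
\[
\tfrac124^{-j}\le t-\theta\le\tfrac524^{-j}.
\]
The clocks with index less than $j$ have total rate at most $4^j/3$. Given such a $\theta$, the probability that none of them rings in $[\theta,t]$, while the $j$-th does ring, is at least $e^{-1}(1-e^{-1/2})>1/7$. On this event the first $j-1$ coordinates are unchanged and the others are uniformly distributed, so $X_t=(y,0)$ with probability $2^{-(L-j+1)}$. Summing over $j$ gives
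\[
{\mathbb P}(X_t=(y,0))\ge\sum_{j\colon y_j=1}2^{-j}\cdot\frac78\cdot\frac17\cdot2^{-(L-j+1)}
=\frac{2^{-L}}{16}\sum_jy_j .
\]

Let $B:=\{(y,0)\colon\sum_jy_j\ge L/2\}$. The transition probabilities are continuous in $\varepsilon$, uniformly for $t\in[1,2]$. We can therefore fix $\varepsilon\in(0,1/3]$ such that
\[
{\mathbb P}(X_t=(y,0))\ge2^{-L}L/40\qquad\mbox{for all }(y,0)\in B\mbox{ and }t\in J_y .
\]
For this $\varepsilon$ the chain is irreducible. It is reversible with respect to the probability
\[
\nu(y,i):=Z^{-1}2^{-L}\varepsilon^i,\qquad Z:=\sum_{i=0}^M\varepsilon^i\in[1,3/2],
\]
so its generator $Q$ is self-adjoint in $L^2(\nu)$. Moreover $\nu(B)\ge1/3$.

Let $f$ be the density of the initial distribution with respect to $\nu$. By reversibility, $e^{tQ}f$ is the density of the distribution of $X_t$. Since $\nu(y,0)\le2^{-L}$, we conclude that $e^{tQ}f(y,0)\ge L/40$ whenever $(y,0)\in B$ and $t\in J_y$. \eop

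\end{document}
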